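\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{innerthm}{Theorem}
\newenvironment{mainthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{maincor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Mod}{Mod}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\hat}{\widehat}
\newcommand{\Q}{\mathcal Q}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb R)}
\newcommand{\Nab}{N_{(\hat\alpha,\hat\beta)}}
\newcommand{\eps}{\varepsilon}

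\begin{document}

\title{On volumes of typical filling pairs and mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a hyperbolic surface of genus $g$ with $k$ punctures, other than the once-punctured torus. A filling pair of multicurves $(\alpha,\beta)$ lifts to a hyperbolic link in the projectivized tangent bundle of $S$. We show that for almost every pair the volume of this link is asymptotic to $2\pi(3g-3+k)\log\iota(\alpha,\beta)$. The formula comes from an exact law for mapping tori. Whenever the axes of pseudo-Anosov maps equidistribute with respect to an $\SL$-invariant measure, the ratio of volume to entropy converges to an explicit rational multiple of $\pi$ that depends only on the singularities. For almost every pseudo-Anosov map of a closed surface, the limit is $\frac{5\pi}{3}(g-1)$.
\end{abstract}

\maketitle

\section{Introduction}

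Throughout, $S=\Sigma_{g,k}$ is an orientable surface of genus $g$ with $k$ punctures, with $\chi(S)<0$ and complexity $\kappa(S)=3g-3+k\geq1$. The lines tangent to a collection $\Gamma$ of primitive essential closed curves in minimal position sweep out a link $\hat\Gamma$ in the projectivized tangent bundle $PT(S)$, called the \emph{canonical lift}. If $\Gamma$ fills and has no parallel components, then $N_{\hat\Gamma}=PT(S)\setminus\hat\Gamma$ is hyperbolic of finite volume \cite{FH}, and one would like to read this volume from the curves. We do so, with vanishing relative error, for almost every pair of multicurves.

The known general estimates lose at least a multiplicative constant. There is an upper bound in terms of length \cite{BPS}, and there are lower bounds obtained by counting arcs \cite{RM,CKMV}. For a filling pair of multicurves, Cremaschi, Rodr\'iguez-Migueles and Yarmola \cite{CRY} proved that the volume is coarsely a Weil--Petersson distance between strata, with constants depending on $S$. On certain surfaces they also built sequences of pairs whose volume is comparable to the logarithm of their length, and they suggested that this rate is the right one more generally.

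\medskip
\noindent{\bf Asymptotics for filling pairs.} An \emph{integral multicurve} is a disjoint union of essential simple closed curves in which parallel copies are allowed. All copies count towards the intersection number $\iota$ and towards length, but only one is drilled. Given a growing family of finite sets, we say that $f_1\sim f_2$ for \emph{almost all} elements if, for each $\eps>0$, the proportion of elements with $|f_1/f_2-1|<\eps$ tends to one.

\begin{mainthm}{A}
Let $S\neq\Sigma_{1,1}$. Among the $\Mod(S)$-orbits of filling pairs of integral multicurves with $\iota(\alpha,\beta)\leq R$, as $R\to\infty$, almost all satisfy
\[
\vol(\Nab)\sim 2\pi\,\kappa(S)\,\log\iota(\alpha,\beta).
\]
For $S=\Sigma_{1,1}$ the same holds with $\pi$ in place of $2\pi\kappa(S)$.
\end{mainthm}

\noindent{\bf Asymptotics in length.} One can instead draw the two multicurves independently on a fixed hyperbolic surface. Logarithmic growth turns out to be the typical behavior, with a coefficient that does not depend on the metric.

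\begin{mainthm}{B}
Let $X$ be a finite-area hyperbolic structure on $S\neq\Sigma_{1,1}$. Among pairs of integral multicurves with $\ell_X(\alpha),\ell_X(\beta)\leq L$, as $L\to\infty$, almost all fill and satisfy
\[
\vol(\Nab)\sim 4\pi\,\kappa(S)\,\log L .
\]
For $S=\Sigma_{1,1}$ the coefficient is $2\pi$. This statement and Theorem A remain true when the topological types of $\alpha$ and $\beta$ are prescribed, for instance when both are simple closed curves.
\end{mainthm}

\subsection{Volume and entropy of mapping tori}

These results rest on a theorem about fibered manifolds. Let $\psi$ be a pseudo-Anosov map of $S$ with dilatation $\lambda(\psi)$ and mapping torus $M_\psi$. Brock \cite{Br03} showed that $\vol(M_\psi)$ is comparable to Weil--Petersson translation length. The ratio of volume to the entropy $\log\lambda(\psi)$ was studied by Kin, Kojima and Takasawa \cite{KKT}. It can be arbitrarily small, and it is at most $3\pi|\chi(S)|$ by a theorem of Kojima and McShane \cite{KM}; see also \cite{BB}. For random walks on $\Mod(S)$, Viaggi \cite{Vi} proved that the volume per step has a limit. We know of no earlier case in which a limit of this kind has been evaluated.

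\begin{defin}
Let $\Q$ be a stratum of unit-area quadratic differentials on $S$, and write $p_x\pi$ for the cone angle at a puncture or zero $x$. Set
\[
v(\Q)=\frac{\pi}{4}\Bigg(\sum_{\text{punctures }x}p_x\;+\sum_{\text{other zeros }x}\Big(p_x-\frac4{p_x}\Big)\Bigg).
\]
\end{defin}

\begin{mainthm}{C}
Let $\Psi_n$ be finite collections of pseudo-Anosov maps of $S$ whose axes lie in $\Q$ and equidistribute with respect to an $\SL$-invariant probability measure on $\Q$. Then
\[
\lim_{n\to\infty}\frac{\sum_{\psi\in\Psi_n}\vol(M_\psi)}{\sum_{\psi\in\Psi_n}\log\lambda(\psi)}=v(\Q).
\]
\end{mainthm}

The limit does not depend on the measure: it is the same on a Teichm\"uller curve as on the whole stratum. When every zero is punctured, Gauss--Bonnet gives $v(\Q)=\frac\pi2|\chi(S)|$, which is one sixth of the Kojima--McShane bound.

We deduce Theorem C from exact identities. Let $g_t$ be the Teichm\"uller flow, let $X(q)$ be the Riemann surface underlying $q$, and let $V_R$ be the renormalized volume of a quasi-Fuchsian manifold. Let $\Q^*\subset\Q$ consist of the differentials with no horizontal saddle connection.

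\begin{mainthm}{D}
Let $S$ be closed. There is a bounded continuous function $F:\Q^*\to\mathbb R$ such that
\[
\vol(M_\psi)=\int_0^{\log\lambda(\psi)}F(g_tq)\,dt
\]
whenever $q\in\Q$ lies on the axis of a pseudo-Anosov map $\psi$. For every $\SL$-invariant probability measure $\nu$ on $\Q$ and every $T\geq0$,
\[
\int F\,d\nu=v(\Q)\qquad\text{and}\qquad\int V_R\big(X(g_Tq),X(q)\big)\,d\nu(q)=v(\Q)\log\cosh T .
\]
\end{mainthm}

\begin{rem}
Integrating the variation of $V_R$ along a path is the method of \cite{Sc,KM,BB}. Masai \cite{Ma} studied the limits of $V_R$ in which one boundary surface degenerates, and $F$ is the derivative of such a limit. The idea of averaging over circles in a Teichm\"uller disk comes from the Kontsevich--Forni formula for sums of Lyapunov exponents \cite{Ko,Fo}. It is natural here because $V_R$ is a K\"ahler potential \cite{Mc,TT}. For closed $S$, the number $v(\Q)/6\pi$ is the local term in the formula of Eskin, Kontsevich and Zorich \cite{EKZ}, while their Siegel--Veech term has no counterpart for volume. Our proof is direct and uses none of these formulas.
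\end{rem}

\subsection{Examples}

Theorem C can be combined with any equidistribution theorem for closed orbits. Here are two instances, followed by the analogous statement for rays.

\begin{maincor}{E}
Let $S$ be closed of genus $g$. Among closed Teichm\"uller geodesics of length at most $R$ in moduli space, as $R\to\infty$, almost all satisfy
\[
\vol(M_\psi)\sim\tfrac{5\pi}{3}(g-1)\log\lambda(\psi).
\]
\end{maincor}

\begin{maincor}{F}
For a fundamental discriminant $D>0$, associate to each class of binary quadratic forms of discriminant $D$ the once-punctured torus bundle whose monodromy is its fundamental automorph. As $D\to\infty$, the total volume of these bundles is asymptotic to $\frac\pi2\sqrt D\,L(1,\chi_D)$.
\end{maincor}

\begin{maincor}{G}
Let $S$ be closed and let $\nu$ be an $\SL$-invariant probability measure on $\Q$. For $\nu$-almost every $q$, the quasi-Fuchsian manifold determined by $X(g_Tq)$ and $X(q)$ has convex core volume $v(\Q)T+o(T)$.
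\end{maincor}

\begin{rem}
Puncturing a regular point adds $\pi/2$ to $v(\Q)$. This leads us to expect that the canonical lift complement of a typical non-simple closed geodesic of length $\ell$ has volume asymptotic to $\pi\ell/2$. We do not prove this. See \cite{BrPS,CKMV} for evidence of linear growth.
\end{rem}

\noindent{\bf Outline.} Section 2 lists the results we quote. Section 3 contains the computation that produces $v(\Q)$. Theorems C and D are proved in Section 4, and Theorem A in Section 5. Section 6 derives Theorem B and the corollaries.

\section{Preliminaries}

\subsection{3-manifolds}

By Shimizu's lemma, an orientable finite-volume hyperbolic $3$-manifold has disjoint embedded open cusp neighborhoods, on each of whose boundaries the shortest slope has length $1$. We call them the \emph{standard} neighborhoods.

\begin{thm}[\cite{Th}, {\cite[Theorem 1.1]{FKP}}]\label{filling}
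Let $M$ be an orientable finite-volume hyperbolic $3$-manifold.
\begin{enumerate}
\item A hyperbolic Dehn filling of $M$ has volume at most $\vol(M)$. The volumes converge to $\vol(M)$ as all filling slopes tend to infinity.
\item If the filling slopes have length at least $\ell>2\pi$ on disjoint cusp neighborhoods, then the filling is hyperbolic, with volume at least $(1-4\pi^2/\ell^2)^{3/2}\vol(M)$.
\end{enumerate}
\end{thm}

On a cusp torus of $M_\psi$, the \emph{longitude} is the slope of the fiber. The \emph{height} is the area divided by the length of the longitude. Every other slope is at least as long as the height.

\begin{thm}[{\cite[Theorem 1.2]{FS}}]\label{height}
Suppose that a pseudo-Anosov map $\psi$ fixes a puncture $x$. Then the area and the height of the maximal cusp of $M_\psi$ at $x$ are both comparable to the stable translation length of $\psi$ on the complex of arcs with an endpoint at $x$. The multiplicative constants depend only on the surface.
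\end{thm}

In particular the longitude of the maximal cusp has bounded length. So the height of the standard neighborhood is also comparable to this translation length.

\subsection{Quasi-Fuchsian manifolds}

Write $\mathcal S_zf$ for the Schwarzian derivative of $f$ in a coordinate $z$. If $f$ is univalent on $\{|z|<r\}$, the Kraus--Nehari inequality states that
\begin{equation}\label{nehari}
|\mathcal S_zf(z)|\leq\frac{6r^2}{(r^2-|z|^2)^2}.
\end{equation}

Let $S$ be closed. For $X,Y$ in Teichm\"uller space $\mathcal T(S)$, let $Q(X,Y)$ be the quasi-Fuchsian manifold with conformal boundary $X\sqcup\overline Y$. Let $V_C(X,Y)$ be the volume of its convex core and $V_R(X,Y)$ its renormalized volume. The Schwarzian of the Riemann map onto the component of the domain of discontinuity that covers $X$ descends to a holomorphic quadratic differential $\phi(X,Y)$ on $X$. By \eqref{nehari}, $|\phi(X,Y)|$ is at most $\frac32$ times the hyperbolic area form.

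\begin{thm}\label{VR}
The function $V_R$ is smooth and $\Mod(S)$-invariant, and $V_R(X,X)=0$. Moreover:
\begin{enumerate}
\item \cite{TT,KS,BBB} The derivative of $V_R(\cdot,Y)$ at $X$, in the direction of a Beltrami differential $\mu$, is $\Re\int_X\mu\,\phi(X,Y)\,dx\,dy$.
\item \cite{Sc,BBB} $V_C-6\pi|\chi(S)|\leq V_R\leq V_C$.
\item \cite{BB,KM} For pseudo-Anosov $\psi$, the difference $V_C(\psi^{-j}X,\psi^jX)-2j\vol(M_\psi)$ is bounded independently of $j\geq0$.
\end{enumerate}
\end{thm}

By (1) and Cauchy--Schwarz, $V_R(\cdot,Y)$ is Lipschitz for the Weil--Petersson metric $d_{WP}$, with a constant depending only on $S$.

\subsection{Flat surfaces}

Quadratic differentials may have simple poles at the punctures. Away from its zeros and the punctures, a differential is $dw^2$ in \emph{flat coordinates} $w$, which are unique up to $w\mapsto\pm w+c$. The group $\SL$ acts on these coordinates, and hence on each stratum $\Q$ of the moduli space of unit-area differentials. We write $g_t=\operatorname{diag}(e^t,e^{-t})$ and let $r_\theta$ be the rotation $w\mapsto e^{i\theta}w$. The velocity of $X(g_tq)$ at $t=0$ is the Beltrami differential $d\bar w/dw$. The axis of a pseudo-Anosov map $\psi$ is a closed $g_t$-orbit in $\Q^*$, which we traverse for time $\log\lambda(\psi)$.

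Each component of a stratum carries the Masur--Veech probability measure, which is $\SL$-invariant and $g_t$-ergodic. Orbit segments, or finite unions of them, \emph{equidistribute} with respect to $\nu$ if their normalized length measures converge weakly to $\nu$. The length of the shortest saddle connection of $q$ is denoted $\sys(q)$.

\begin{lem}\label{integrable}
If $\nu$ is an $\SL$-invariant probability measure on $\Q$, then $\nu(\Q^*)=1$ and $\log^+(1/\sys)$ is $\nu$-integrable.
\end{lem}

\begin{proof}
Each differential has countably many saddle connections, so the first claim follows from rotation invariance.

Let $h_s$ be the horocycle flow that fixes horizontal vectors. Minsky and Weiss \cite[Theorem 6.3]{MW} give constants $C,a,\rho>0$, depending only on $S$, with the following property. If each saddle connection of $q$ has length at least $\rho$ somewhere along $\{h_sq:0\leq s\leq s_0\}$, then $\sys<\eps$ on a proportion at most $C\eps^a$ of this arc. For $q\in\Q^*$ the hypothesis holds once $s_0$ is large. Integrating over $q$ and letting $s_0\to\infty$ gives $\nu(\sys<\eps)\leq C\eps^a$.
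\end{proof}

The next lemma is a standard consequence of ergodicity.

\begin{lem}\label{typical}
Let $\nu$ be a $g_t$-ergodic probability measure on $\Q$. Let $P_n$ be finite families of orbit segments whose lengths tend to infinity outside a vanishing proportion of $P_n$. Suppose that the average over $P_n$ of the normalized length measures converges to $\nu$. Then, for each neighborhood of $\nu$, the proportion of segments whose measure lies in that neighborhood tends to one.
\end{lem}

\begin{proof}
The measures of mass at most one form a compact space in the vague topology, and $P_n$ defines a probability distribution on this space. Any limit of these distributions is carried by $g_t$-invariant measures and has barycenter $\nu$. It is therefore carried by measures of mass one. Since $\nu$ is extreme among invariant probability measures, the limit is the point mass at $\nu$.
\end{proof}

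\section{The Schwarzian along a Teichm\"uller disk}

In this section $S$ is closed, the stratum $\Q$ is fixed, and $v=v(\Q)$. For a marked differential $q$ and $T\geq0$, define
\[
F_T(q)=\Re\int\phi\big(X(q),X(g_{-T}q)\big)\,dA .
\]
Here $\phi$ is written in the flat coordinates of $q$, and $dA$ is flat area. The function $F_T$ descends to $\Q$, and $|F_T|\leq3\pi|\chi(S)|$. Theorem \ref{VR}(1) gives
\begin{equation}\label{integral}
V_R\big(X(g_Tq),X(q)\big)=\int_0^TF_t(g_tq)\,dt .
\end{equation}

We will compute the mean of $F_T$ by taking Schwarzians with respect to the flat structure instead of the hyperbolic one. Given $q$, of any area, and $Y\in\mathcal T(S)$, let $f$ be the equivariant conformal map from the universal cover of $X(q)$ onto the corresponding component of the domain of discontinuity of $Q(X(q),Y)$. Then $\sigma=\mathcal S_wf$ descends to a function on the complement of the zeros of $q$.

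At a zero of angle $p\pi$, center $w$ at the zero. Then $\zeta=w^{2/p}$ is a holomorphic coordinate, and the chain rule for Schwarzians gives
\begin{equation}\label{pole}
\sigma=\frac{a_p}{w^2}+(\mathcal S_\zeta f)\Big(\frac{d\zeta}{dw}\Big)^2,\qquad a_p=\frac12\Big(1-\frac4{p^2}\Big).
\end{equation}
The first term has mean zero on each circle about the zero. The second is $O(|w|^{4/p-2})$ and hence integrable. So we may define the principal value
\[
I(q,Y)=\lim_{\eps\to0}\int_{S\setminus B_\eps}\sigma\,dA ,
\]
where $B_\eps$ is the flat $\eps$-neighborhood of the zeros. It is unchanged by rescaling $q$, and
\begin{equation}\label{weight}
I(r_\theta q,Y)=e^{-2i\theta}I(q,Y).
\end{equation}

When $Y=X(q)$, the map $f$ is the Fuchsian uniformization. Put $I_0(q)=I(q,X(q))$, which is a function on $\Q$. By the chain rule again,
\begin{equation}\label{difference}
F_T(q)=\Re I\big(q,X(g_{-T}q)\big)-\Re I_0(q).
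\end{equation}

\begin{lem}\label{fuchsian}
For every $\SL$-invariant probability measure $\nu$ on $\Q$, the function $I_0$ is integrable and $\int I_0\,d\nu=0$.
\end{lem}

\begin{proof}
Constants in this proof depend only on $\Q$. Let $s=\sys(q)$ and let $r(x)$ be the distance from $x$ to the zeros. The universal cover is CAT(0), so it contains an embedded Euclidean disk of radius $r(x)$ about each lift of $x$. Hence $|\sigma|\leq6/r^2$ by \eqref{nehari}. The set $\{r\leq u\}$ has area at most $Cu^2$, and the total area is $1$. Summing over dyadic values of $u$ gives
\[
\int_{\{r\geq s/4\}}|\sigma|\,dA\leq C\big(1+\log^+(1/s)\big).
\]

The disks of radius $s/2$ about the zeros are embedded. On the disk of radius $s/4$, the first term of \eqref{pole} contributes nothing. The second contributes at most the integral of $|\mathcal S_\zeta f|$ with respect to area in the $\zeta$-plane. This is bounded by a constant, by \eqref{nehari} applied to the larger disk.

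Thus $|I_0|\leq C(1+\log^+(1/\sys))$, which is integrable by Lemma \ref{integrable}. The integral vanishes by \eqref{weight} and rotation invariance.
\end{proof}

For $|\tau|<1$, the charts $w_\tau=w+\tau\bar w$ define a quadratic differential $q_\tau$, with area form $(1-|\tau|^2)\,dA$. The surfaces $X(q_\tau)$ form the Teichm\"uller disk of $q$. The following identity is the source of all the constants in this paper.

\begin{prop}\label{key}
For each $q$ there is a holomorphic function $H$ on the unit disk such that
\[
I\big(q_\tau,X(q)\big)=v\,\bar\tau+(1-|\tau|^2)H(\tau).
\]
\end{prop}

\begin{proof}
Identify the universal cover of $X(q)$ with the upper half-plane. Let $f_\tau$ be the quasiconformal map fixing $0,1,\infty$ whose Beltrami coefficient is $\tau\,d\bar w/dw$ on the upper half-plane and zero on the lower one. Its restriction to the upper half-plane is the map $f$ associated with $q_\tau$ and $Y=X(q)$. Put $\sigma_\tau=\mathcal S_{w_\tau}f_\tau$.

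\smallskip
\noindent{\bf Claim.} At each point $x$ that is not a zero, $\sigma_\tau(x)$ is holomorphic in $\tau$.

\smallskip
\noindent\emph{Proof of Claim.} Center $w$ at a lift of $x$. By Cauchy's formula, the $j$-th derivative of $f_\tau$ with respect to $w_\tau$ at this point is
\[
\frac{j!}{2\pi i}\oint_{|w|=\delta}\frac{f_\tau\cdot(dw+\tau\,d\bar w)}{(w+\tau\bar w)^{j+1}}
\]
for small $\delta$. At each point of the contour, $f_\tau$ is holomorphic in $\tau$ by the Ahlfors--Bers theorem. So all these derivatives are holomorphic in $\tau$, and the first never vanishes. \hfill$\square$

\smallskip
Let $B_\eps$ and $dA$ continue to refer to the fixed differential $q$. By the Claim,
\[
H_\eps(\tau)=\int_{S\setminus B_\eps}\sigma_\tau\,dA
\]
is holomorphic. Near a zero of angle $p\pi$, write $w=re^{i\vartheta}$ with $0\leq\vartheta<p\pi$, and put $u=e^{-2i\vartheta}$. Then $w_\tau=w(1+\tau u)$, so \eqref{pole} becomes
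\begin{equation}\label{polar}
\sigma_\tau\,dA=\Big(\frac{a_p\,u}{(1+\tau u)^2}+O(r^{4/p})\Big)\frac{dr}{r}\,d\vartheta .
\end{equation}
The error is locally uniform in $\tau$, by \eqref{nehari} in the coordinate $w_\tau^{2/p}$. The main term is a power series in $u$ with no constant term, so its integral in $\vartheta$ vanishes. Hence $H_\eps$ converges locally uniformly to a holomorphic function $H$.

The definition of $I(q_\tau,X(q))$ removes the sets $\{|w_\tau|<\eps\}=\{r<\eps/|1+\tau u|\}$, rather than the sets $\{r<\eps\}$. Integrating \eqref{polar} between the two radii and letting $\eps\to0$, we find
\[
\frac{I(q_\tau,X(q))}{1-|\tau|^2}=H(\tau)+\sum_{\text{zeros}}a_p\int_0^{p\pi}\frac{u\,\log|1+\tau u|}{(1+\tau u)^2}\,d\vartheta .
\]
Now
\[
\frac{u}{(1+\tau u)^2}=\sum_{j\geq1}j(-\tau)^{j-1}u^j,\qquad
\log|1+\tau u|=\sum_{j\geq1}\frac{(-1)^{j-1}}{2j}\big(\tau^ju^j+\bar\tau^ju^{-j}\big).
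\]
The constant term of the product is $\frac12\sum_{j\geq1}\tau^{j-1}\bar\tau^j=\frac{\bar\tau}{2(1-|\tau|^2)}$. So each zero contributes
\[
\tfrac12\,p\pi a_p\,\bar\tau=\tfrac\pi4\big(p-\tfrac4p\big)\bar\tau
\]
to $I(q_\tau,X(q))$. These contributions add up to $v\bar\tau$.
\end{proof}

\begin{cor}\label{mean}
For every $\SL$-invariant probability measure $\nu$ on $\Q$ and every $T\geq0$, we have $\int F_T\,d\nu=v\tanh T$.
\end{cor}

\begin{proof}
If $\tau=e^{2i\theta}\tanh T$, then $q_\tau$ is a rescaling of $r_\theta g_Tr_{-\theta}q$. By \eqref{weight} and Proposition \ref{key},
\[
I\big(g_Tr_{-\theta}q,X(q)\big)=v\tanh T+\frac{e^{2i\theta}H(e^{2i\theta}\tanh T)}{\cosh^2T}.
\]
The last term has mean zero in $\theta$. Since $X(r_{-\theta}q)=X(q)$, equation \eqref{difference} gives
\[
\frac1\pi\int_0^\pi(F_T+\Re I_0)(g_Tr_{-\theta}q)\,d\theta=v\tanh T .
\]
Integrate over $q$, using the invariance of $\nu$ and Lemma \ref{fuchsian}.
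\end{proof}

\section{Volumes of mapping tori}

We first let $T\to\infty$, still assuming that $S$ is closed.

\begin{lem}\label{limit}
For each $q\in\Q^*$ there is a number $F(q)$ such that $F_{T_n}(q_n)\to F(q)$ whenever $q_n\to q$ in $\Q$ and $T_n\to\infty$.
\end{lem}

\begin{proof}
Choose markings so that $q_n\to q$, and put $X_n=X(q_n)$ and $Y_n=X(g_{-T_n}q_n)$. By \eqref{nehari}, the differentials $\phi(X_n,Y_n)$ stay in a compact subset of the cotangent bundle of $\mathcal T(S)$. The velocity vectors with which they are paired converge. So it suffices to show that any accumulation point $\phi$ is determined by $q$.

The projective structure on $X(q)$ with Schwarzian $\phi$ has an injective developing map, by Hurwitz's theorem. Its holonomy $\rho$ is therefore a Kleinian surface group with $X(q)$ as one component of its conformal boundary. It is the algebraic limit of the groups of $Q(X_n,Y_n)$ along a subsequence.

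Let $\eta_n\to\eta$ be the measured laminations corresponding to the horizontal foliations of $q_n$ and $q$. The extremal length of $\eta_n$ on $Y_n$ is $e^{-2T_n}$, so its hyperbolic length on $Y_n$ is at most $\sqrt{2\pi|\chi(S)|}\,e^{-T_n}$. By Bers' inequality, its length in $Q(X_n,Y_n)$ is at most twice this. The length of the realizable part of a measured lamination is jointly continuous in the lamination and the Kleinian surface group \cite{Br00}. Hence $\eta$ is not realizable for $\rho$.

Since $q\in\Q^*$, the lamination $\eta$ is minimal and filling. Its support is thus the ending lamination of the other end of $\rho$. By the Ending Lamination Theorem \cite{BCM}, the end invariants $X(q)$ and $\eta$ determine $\rho$ up to conjugacy. They therefore determine $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem D]
The function $F$ of Lemma \ref{limit} satisfies $|F|\leq3\pi|\chi(S)|$. Given $q_n\to q$ in $\Q^*$, choose $T_n\geq n$ with $|F_{T_n}(q_n)-F(q_n)|<1/n$. The lemma then gives $F(q_n)\to F(q)$, so $F$ is continuous.

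Corollary \ref{mean} and \eqref{integral} give the formula for the mean of $V_R$. Since $\nu(\Q^*)=1$, dominated convergence gives $\int F\,d\nu=v(\Q)$.

Finally, let $q$ lie on the axis of $\psi$ and put $\ell=\log\lambda(\psi)$. By Theorem \ref{VR}(2),(3), equation \eqref{integral}, and periodicity,
\[
2j\vol(M_\psi)+O(1)=\int_0^{2j\ell}F_t(g_tq)\,dt=\sum_{i=0}^{2j-1}\int_0^\ell F_{t+i\ell}(g_tq)\,dt .
\]
Divide by $2j$ and let $j\to\infty$.
\end{proof}

For later use, note that if $q\in\Q^*$, then $\int_0^sF(g_tq)\,dt$ is the limit of $V_R(X(g_sq),Y)-V_R(X(q),Y)$ with $Y=X(g_{-T}q)$ and $T\to\infty$. Hence
\begin{equation}\label{wp}
\Big|\int_0^sF(g_tq)\,dt\Big|\leq C(S)\,d_{WP}\big(X(q),X(g_sq)\big).
\end{equation}

As in \cite{BB}, we reach punctured surfaces through branched covers.

\begin{lem}\label{cover}
Suppose that $S$ has punctures and let $m\geq7$. There is a closed surface $S_m$, regularly covering the filled-in surface with some degree $d$, that is branched to order $m$ over each puncture and nowhere else. It can be chosen so that the following hold.
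\begin{enumerate}
\item Every homeomorphism of $S$ lifts to $S_m$. Pulling back and rescaling defines a continuous $\SL$-equivariant map from $\Q$ to a stratum $\Q_m$ on $S_m$.
\item $v(\Q_m)/d\to v(\Q)$ as $m\to\infty$.
\item Every lift $\tilde\psi$ of a pseudo-Anosov map $\psi$ satisfies
\[
(1-4\pi^2/m^2)^{3/2}\vol(M_\psi)\leq\tfrac1d\vol(M_{\tilde\psi})\leq\vol(M_\psi).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Replace the punctures by cone points of order $m$. The resulting orbifold is hyperbolic, so its fundamental group has a torsion-free characteristic subgroup of finite index. The corresponding cover satisfies (1).

A puncture of angle $p\pi$ has $d/m$ preimages, each of angle $pm\pi$. It therefore contributes $\frac\pi4\big(p-\frac4{pm^2}\big)$ to $v(\Q_m)/d$. Every other zero has $d$ preimages of the same angle. This gives (2).

The manifold $M_{\tilde\psi}$ is a Dehn filling of a $d$-fold cover of $M_\psi$, and each filling slope covers a longitude $m$ times. So these slopes have length at least $m$ on the preimages of the standard neighborhoods, and (3) follows from Theorem \ref{filling}.
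\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\nu_n\to\nu$ be the normalized length measures on the axes. If $S$ is closed, the ratio in question is $\int F\,d\nu_n$ by Theorem D. Both $\nu_n$ and $\nu$ give full mass to $\Q^*$. By the open set criterion for weak convergence, $\nu_n\to\nu$ as measures on the subspace $\Q^*$. Since $F$ is bounded and continuous there,
\begin{equation}\label{converge}
\int F\,d\nu_n\longrightarrow\int F\,d\nu=v(\Q).
\end{equation}

If $S$ has punctures, fix $m$ and lift each map to $S_m$. Dilatations are unchanged, and the lifted axes equidistribute with respect to the image of $\nu$ in $\Q_m$. Apply the closed case and Lemma \ref{cover}(3). Then let $m\to\infty$ and use Lemma \ref{cover}(2).
\end{proof}

\section{Filling pairs and proof of Theorem A}

Let $(\alpha,\beta)$ be a filling pair of integral multicurves in minimal position. Place a unit square at each crossing, with $\alpha$ horizontal and $\beta$ vertical. The squares glue up to a quadratic differential on $S$, in which a complementary region with $2p$ sides becomes a point of angle $p\pi$. This identifies $\Mod(S)$-orbits of filling pairs with \emph{square-tiled surfaces}, the differentials whose saddle connections all have holonomy in $\mathbb Z+i\mathbb Z$.

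Let $q$ be the unit-area rescaling and put $T=\frac12\log\iota(\alpha,\beta)$. We call $\{g_tq:|t|\leq T\}$ the \emph{segment} of the pair. We write $S'$ for the surface obtained from $S$ by puncturing all zeros of $q$.

Fix a component $\Q$ of a stratum, and let $h$ be the complex dimension of the corresponding space of differentials of arbitrary area. In each period chart, the square-tiled surfaces form a lattice $\Lambda\oplus i\Lambda$ with $\Lambda\subset\mathbb R^h$. We use the standard count \cite{EO01,EO06}; see also \cite{DGZZ}. It says that the number of these surfaces with at most $R$ squares is asymptotic to $cR^h$. Here $c$ is the volume of the region of area at most one, for the Lebesgue measure normalized by the lattice. Normalizing the measure of this region and projecting to $\Q$ gives the Masur--Veech measure $\nu$.

\begin{lem}\label{equi}
Fix a neighborhood of $\nu$. Among the pairs in $\Q$ with $\iota(\alpha,\beta)\leq R$, the proportion whose segment has normalized length measure in this neighborhood tends to one.
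\end{lem}

\begin{proof}
Let $\varphi$ be continuous with compact support on $\Q$, and extend it to be invariant under rescaling. Fix $\eps>0$ and let $|t|\leq(\frac12-\eps)\log R$.

Applying $R^{-1/2}g_t$ to the surfaces with at most $R$ squares gives the points of area at most one in the lattice
\[
R^{-1/2}\big(e^t\Lambda\oplus ie^{-t}\Lambda\big).
\]
In each chart this lattice has covolume $R^{-h}$ and mesh $O(R^{-\eps})$. The points of area less than $\delta$ make up a proportion $\delta^h+o(1)$ of the total. The rest of the support of $\varphi$ is compact, and there the sum of $\varphi$ over the lattice, multiplied by $R^{-h}$, is a Riemann sum. (The surfaces with extra automorphisms lie in a closed null set and do not affect its limit.) Letting $\delta\to0$, we see that the average of $\varphi(g_tq)$ tends to $\int\varphi\,d\nu$, uniformly for $t$ in the stated range.

For almost all pairs $T\sim\frac12\log R$, so this range covers all but a fraction $O(\eps)$ of the segment. Since $\eps$ is arbitrary, the average of the measures of the segments converges to $\nu$. Now apply Lemma \ref{typical}.
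\end{proof}

\begin{prop}\label{pairs}
Let $(\alpha_n,\beta_n)$ be filling pairs in a fixed stratum, with $\iota(\alpha_n,\beta_n)\to\infty$. Suppose that their segments equidistribute with respect to an $\SL$-invariant probability measure $\nu$. Then
\[
\vol\big(N_{(\hat\alpha_n,\hat\beta_n)}\big)\sim\pi\,|\chi(S')|\,\log\iota(\alpha_n,\beta_n).
\]
\end{prop}

\begin{proof}
We mostly suppress the index $n$. Regard $q$ as a differential on $S'$, lying in a stratum $\Q$ with $v(\Q)=\frac\pi2|\chi(S')|$, and push $\nu$ forward to this stratum. Represent the curves to be drilled by the cores of the maximal horizontal and vertical cylinders. Write $N=\Nab$, and let $N'$ be the complement of the same link in $PT(S')$. Both manifolds are hyperbolic.

\smallskip
\emph{Step 1: Pass to a mapping torus.} As in \cite[Section 3]{CRY}, the flat structure identifies $PT(S')$ with $S'\times\mathbb{RP}^1$, so that $\hat\alpha$ and $\hat\beta$ lie on two different levels.

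Let $K$ be a positive multiple of $n!\cdot\iota(\alpha,\beta)!$. Following Thurston's construction \cite{Th88}, let $A$ and $B$ be the affine multitwists about $\alpha$ and $\beta$ with derivatives
\[
\begin{pmatrix}1&K\\0&1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\K&1\end{pmatrix}.
\]
All their twisting exponents are multiples of $n!$. The map $\psi=AB$ of $S'$ is pseudo-Anosov, and $M_\psi$ is obtained from $N'$ by filling the cusps of $\hat\alpha\cup\hat\beta$. The slopes tend to infinity with $K$. By Theorem \ref{filling}(1), we may take $K=K_n$ so large that
\begin{equation}\label{close}
|\vol(M_\psi)-\vol(N')|\leq1 .
\end{equation}

\smallskip
\emph{Step 2: Describe the axis.} Identify the Teichm\"uller disk of $q$ with the upper half-plane, so that $X(g_tq)=ie^{-2t}$, $A(z)=z+K$ and $B(z)=z/(Kz+1)$. Put $P=ie^{2T}$ and $P'=ie^{-2T}$.

The axis of $AB$ joins the roots of $z^2-Kz-1$. As $K\to\infty$ it converges to the imaginary axis, oriented upwards. Likewise the axis of $BA=A^{-1}\psi A$ converges to the imaginary axis, oriented downwards. So one period of the axis of $\psi$ passes successively near
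\[
P',\quad P,\quad AP,\quad AP',\quad ABP' .
\]
This divides the period into four arcs.

We increase $K_n$ so that, in $\Q$, the first and third arcs have length $2T$ and differ pointwise from $\{r_{\pi/2}g_tq:|t|\leq T\}$ and $\{g_tq:|t|\leq T\}$ by elements of $\SL$ within $1/n$ of the identity. Since $\nu$ is rotation invariant, both arcs equidistribute with respect to $\nu$.

\smallskip
\noindent{\bf Claim 1.} $\vol(M_\psi)\sim4\,v(\Q)\,T=\pi|\chi(S')|\log\iota(\alpha,\beta)$.

\smallskip
\noindent\emph{Proof of Claim.} Fix $m$ and apply Lemma \ref{cover} to $S'$, obtaining a cover of degree $d$. For $n\geq d$, the maps $A$ and $B$ lift to multitwists $\tilde A$ and $\tilde B$. Put $\tilde\psi=\tilde A\tilde B$. By Theorem D, $\vol(M_{\tilde\psi})$ is the sum of the integrals of $F$ over the lifts of the four arcs.

The first and third lifted arcs lie in $\Q_m^*$ and equidistribute with respect to an invariant measure. As in \eqref{converge}, each contributes $2T\,v(\Q_m)+o(T)$.

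At $P=X(g_{-T}q)$ each square has width $1/\iota(\alpha,\beta)$ and height $1$. So each horizontal cylinder has modulus at least $1$, and each of its lifts has modulus at least $1/d$. The curves about which $\tilde A$ twists therefore have hyperbolic length at most $\pi d$ on the lifted surface $\tilde P$.

The Weil--Petersson distance to the stratum where a multicurve of length $\ell$ is pinched is $O(\sqrt\ell)$ \cite[Corollary 4.10]{Wo}. A multitwist about that multicurve fixes the stratum pointwise. Hence $d_{WP}(\tilde P,\tilde A\tilde P)$ is bounded independently of $n$. By \eqref{wp}, the second arc contributes $O(1)$. The same argument with $B$ and $P'$ handles the fourth arc.

Thus $\vol(M_{\tilde\psi})/T\to4v(\Q_m)$ for each $m$. Parts (2) and (3) of Lemma \ref{cover} give the Claim. \hfill$\square$

\smallskip
\emph{Step 3: Restore the fibers over the zeros.} If $S'=S$, then $N'=N$ and we are done. Otherwise, $N$ is obtained from $N'$ by filling the cusps over the points of $S\setminus S'$ along their meridians. These cusps are also cusps of $M_\psi$.

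\smallskip
\noindent{\bf Claim 2.} The lengths of these meridians on the standard neighborhoods of $M_\psi$ tend to infinity with $n$.

\smallskip
\noindent\emph{Proof of Claim.} At a point of $S\setminus S'$ the horizontal line field has index $1-p/2\neq0$, so the meridian differs from the longitude. By Theorem \ref{height}, it is enough that the stable translation length of $\psi$ on the arc complex tends to infinity. There is a coarsely equivariant, coarsely Lipschitz map from arcs to curves, so it suffices to prove this for the curve graph $\mathcal C(S')$.

Project $\mathcal T(S')$ to $\mathcal C(S')$ by taking a shortest curve. Choose $q_*$ in the support of $\nu$ with no vertical saddle connection. The projection of the ray $\{X(g_tq_*):t\geq0\}$ is unbounded \cite{Kl}. The axes contain points converging to $q_*$, and their periods tend to infinity. So the projection of a suitable period has diameter tending to infinity.

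Teichm\"uller geodesics project to uniform unparametrized quasi-geodesics \cite{MM}. Consequently, if one period projects to a set of diameter $\Delta$, then $j$ consecutive periods project to a set of diameter at least $j(\Delta/C-C)$, with $C$ depending only on $S'$. The stable translation lengths therefore tend to infinity. \hfill$\square$

\smallskip
Let $M$ be the result of filling $M_\psi$ along these meridians. Performing the fillings in the other order shows that $M$ is also a Dehn filling of $N$. By Claim 2, Theorem \ref{filling} and \eqref{close},
\[
(1-o(1))\vol(M_\psi)\leq\vol(M)\leq\vol(N)\leq\vol(N')\leq\vol(M_\psi)+1 .
\]
Together with Claim 1, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem A]
Fix a component of a stratum and $\eps>0$. By Proposition \ref{pairs}, the ratio $\vol(\Nab)/\log\iota(\alpha,\beta)$ is within $\eps$ of $\pi|\chi(S')|$ whenever $\iota(\alpha,\beta)$ is large and the measure of the segment is close enough to the Masur--Veech measure. By Lemma \ref{equi}, this applies to all but a vanishing proportion of the pairs in the component.

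There are finitely many components, and the count $cR^h$ shows that almost all pairs lie in the stratum of top dimension $h=2\kappa(S)$. If $S\neq\Sigma_{1,1}$, its differentials have a simple pole at each puncture and $4g-4+k$ simple zeros. Then
\[
|\chi(S')|=(2g-2+k)+(4g-4+k)=2\kappa(S).
\]
If $S=\Sigma_{1,1}$, there are no zeros and $|\chi(S')|=1$.
\end{proof}

\section{Applications}

\subsection{Pairs of bounded length}

\begin{proof}[Proof of Theorem B]
Write $\kappa=\kappa(S)$. The integral multicurves, rescaled by $1/L$ and given mass $L^{-2\kappa}$, converge to Thurston measure on the space $\mathcal{ML}$ of measured laminations. The filling pairs form an open subset $U\subset\mathcal{ML}\times\mathcal{ML}$ of full measure. By \cite{GM}, $U$ is equivariantly homeomorphic to the space of marked nonzero quadratic differentials, so $\Mod(S)$ acts properly on it.

Given $\eps>0$, choose an open set $W\subset\{\ell_X<1\}^2$ with compact closure in $U$, so that $LW$ contains all but a proportion $\eps$ of our pairs when $L$ is large. For pairs in $LW$, the ratio $\iota(\alpha,\beta)/L^2$ is bounded above and below, and so $\log\iota(\alpha,\beta)\sim2\log L$. By properness, each $\Mod(S)$-orbit meets $LW$ in a bounded number of points.

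For any fixed tolerance, Theorem A leaves $o(L^{4\kappa})$ exceptional orbits with $\iota=O(L^2)$. The total number of our pairs is comparable to $L^{4\kappa}$. Since $\eps$ is arbitrary, the first assertion follows.

By Mirzakhani's theorem \cite{Mi}, each topological type has positive asymptotic frequency among the integral multicurves of length at most $L$. So the assertion persists for prescribed types. Moreover, when $\eps$ is small, $LW$ contains at least a constant times $L^{4\kappa}$ pairs of these types, and hence meets at least a constant times $L^{4\kappa}$ of their orbits. These orbits therefore have positive lower density among those counted in Theorem A, and that theorem persists as well.
\end{proof}

\subsection{Typical mapping tori and rays}

\begin{proof}[Proof of Corollary E]
By \cite{EM,EMR,Ha}, all but a vanishing proportion of the closed geodesics of length at most $R$ lie in the principal stratum and have length asymptotic to $R$, and together they equidistribute with respect to its Masur--Veech measure. By Lemma \ref{typical}, almost all of them are individually close to equidistributed, so Theorem C applies to them. There are $4g-4$ zeros, each with $p=3$, and hence $v(\Q)=\frac\pi4(4g-4)\cdot\frac53$.
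\end{proof}

\begin{proof}[Proof of Corollary F]
The only stratum on $\Sigma_{1,1}$ is the unit tangent bundle of the modular surface. The puncture has $p=2$, so $v(\Q)=\pi/2$. The axes of the automorphs equidistribute with respect to Haar measure, by Duke's theorem \cite{Du,ELMV}. There are $h(D)$ of them. Each has dilatation $\eps_D=(t+u\sqrt D)/2$, where $(t,u)$ is the least positive solution of $t^2-Du^2=4$. The result follows from Theorem C and Dirichlet's formula $h(D)\log\eps_D=\sqrt D\,L(1,\chi_D)$.
\end{proof}

\begin{proof}[Proof of Corollary G]
We may assume that $\nu$ is ergodic for $\SL$, and hence for $g_t$ by Moore's theorem. Put $E_s=\sup_{t\geq s}|F_t-F|$. By \eqref{integral}, Theorem D and Birkhoff's theorem, almost every $q$ satisfies
\[
\limsup_{T\to\infty}\Big|\frac1T V_R\big(X(g_Tq),X(q)\big)-v(\Q)\Big|\leq\int E_s\,d\nu
\]
for all $s\in\mathbb N$. The right side tends to zero by Lemma \ref{limit} and dominated convergence. Theorem \ref{VR}(2) lets us replace $V_R$ by $V_C$.
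\end{proof}

\end{document}
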